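# Arnold's linked-spheres conjecture: $n+1$ fixed points, but not $2^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1965 Arnold proposed a Poincaré–Birkhoff theorem for $T^n\times B^n$, in which the twist condition is replaced by the linking of boundary spheres with their images. We prove that linking forces $n+1$ fixed points, which is sharp. We disprove, for all large $n$, the conjectured bound of $2^n$ nondegenerate fixed points. We also determine exactly which smooth balls can replace $B^n$.

## 1. Introduction

Let $D\subset\mathbb R^n$ be a compact domain diffeomorphic to the closed unit ball $B^n$. Let $W=T^n\times D$, with the form $dp\wedge dq$. Let $\varphi:W\to W$ be a smooth symplectic diffeomorphism homotopic to the identity, and let $\Phi(q,p)=(Q,P)$ be a lift to $\mathbb R^n\times D$. The displacement $v=Q-q$ is a map $W\to\mathbb R^n$.

We say that $\Phi$ **links spheres** if $v\ne0$ on $\partial W$ and
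$$\ell=\deg\big(v(q,\cdot),D,0\big)\ne0 .$$
Thus each sphere $\{q\}\times\partial D$ is disjoint from its image in $\mathbb R^n\times\partial D$, and $\ell$ is their linking number. For $n=1$ this is Poincaré's twist condition. Fixed points of $\Phi$ are counted modulo $\mathbb Z^n$.

**Conjecture** (Arnold [A]; see [Go]). If $D=B^n$ and $\Phi$ links spheres, then $\varphi$ has at least as many fixed points as a function on $T^n$ must have critical points: $n+1$ in general, and $2^n$ if they are nondegenerate.

### Previous results

The conclusion was known under stronger twist hypotheses.

- Conley and Zehnder [CZ] treated Hamiltonians equal to a nondegenerate quadratic polynomial in $p$ for large $|p|$.
- Banyaga and Golé [BG] treated monotone twist maps. Golé [Go, Appendix B] records the general conjecture as open.
- Fonda and Ureña [FU1, FU2] and Fonda and Gidoni [FG] proved both bounds for Hamiltonian maps whose displacement avoids prescribed rays or cones along $\partial D$. They do not require $W$ to be invariant.

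I know of no earlier proof that linking alone forces even one fixed point when $n\ge2$. The recent counterexamples to versions of Arnold's conjecture on closed manifolds, such as [J], concern a different statement.

### New results

Let $\nu(p)$ be the unit normal to $\partial D$. Call $p\in\partial D$ *nonresonant* if $k\cdot\nu(p)\neq0$ for all $k\in\mathbb Z^n\setminus0$. Call $D$ **nonresonant** if such points are dense in $\partial D$.

By Baire's theorem, $D$ is resonant exactly when some $k\in\mathbb Z^n\setminus 0$ is tangent to a nonempty open subset of $\partial D$. Such a boundary contains a straight segment. So $B^n$ is nonresonant, as is every strictly convex or real-analytic ball.

**Theorem A.** *If $D$ is nonresonant and $\Phi$ links spheres, then $\Phi$ has at least $n+1$ fixed points. If there are finitely many, they have at least $n+1$ distinct actions.*

The action is defined in §2. We do not assume that $\varphi$ is Hamiltonian.

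**Corollary.** *Under these hypotheses, let $w\in\mathbb Z^n$ and $k\ge1$ satisfy $|w/k|<\min_{\partial W}|v|$. Then the solutions of $\Phi^k(q,p)=(q+w,p)$ form at least $n+1$ distinct orbits of $\varphi$.*

**Theorem B.** *Let $s\geq1$ and $n>90s$. There is a Hamiltonian diffeomorphism of $T^n\times B^n$ that links spheres with $\ell=1$ and has exactly*
$$(12s-1)\,(3/4)^s\,2^n$$
*fixed points, all nondegenerate. It can be chosen autonomous, integrable near the boundary, and arbitrarily $C^\infty$-close to the identity.*

For $s=19$ this number is less than $2^n$, so the nondegenerate conjecture fails for every $n>1710$. Taking $s=\lfloor(n-1)/90\rfloor$ gives at most $(2-\delta)^n$ fixed points for large $n$, with $\delta>0$ fixed. We do not determine the smallest dimension in which the bound fails.

**Theorem C.** *If $D$ is resonant, some Hamiltonian diffeomorphism of $W$ links spheres and has no fixed point.*

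### Method

The proof of Theorem A uses a compactified graph, as in Viterbo's non-convex Mather theory [V1], and resembles that work in outline. He compactifies the graph to a Lagrangian in $T^*(T^n\times S^n)$ and unwraps the angles by the coverings $q\mapsto kq$. He then detects orbits by comparing the limiting action-filtered cohomology with that of an integrable system.

Here the integrable system comes from the boundary. Before unwrapping, its invariant tori contribute $\chi(T^n)=0$ to Euler characteristics, so the linking number is invisible. In the limit each contributes $\pm1$. Unlike [V1], we unwrap only in space, and we encode the limit in local coefficients. Theorem B comes from constructing an unusually small filtered object of the kind that occurs in this proof.

All our examples rest on the following observation.

**Lemma 1.** *Suppose that the flow of $H:W\to\mathbb R$ preserves $W$ and that $\partial_pH\neq0$ on $\partial W$. For small $\tau>0$, the fixed points of the time-$\tau$ map are the critical points of $H$, and nondegenerate critical points are nondegenerate fixed points. Moreover $v\neq 0$ on $\partial W$, and $\ell=\deg(\partial_pH(q,\cdot),D,0)$.*

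*Proof.* The periods of nonconstant orbits of a Lipschitz vector field are bounded below [Y]. At a nondegenerate zero, the linearized flow has no eigenvalue $1$ for small $\tau>0$. Finally, $v=\tau\partial_pH+O(\tau^2)$. ∎

For example, let $g$ be a function on $T^n$ with $n+1$ critical points, and let $\theta$ be a cutoff equal to $1$ near $0$. Then $H=|p|^2+\varepsilon\theta(p)g(q)$ shows that Theorem A is sharp.

## 2. The compactified graph

In §§2–4 we assume the hypotheses of Theorem A.

**Lemma 2.** *We have $P=p$ on $\partial W$, and $P\,dQ-p\,dq=d\sigma$ for a function $\sigma$ on $W$.*

*Proof.* Let $c\in H^1(W;\mathbb R)=\mathbb R^n$ be the class of the closed form $P\,dQ-p\,dq$. The characteristics of $\partial W$ are the curves $t\mapsto(q+t\nu(p),p)$. The map $\varphi$ permutes them, so $P$ is constant along each.

If $p$ is nonresonant, such a curve is dense in $T^n\times\{p\}$, so $P$ is constant on that torus. Since $Q(\cdot,p)$ is homotopic to the identity, restricting the form to the torus gives $P-p=c$. By density this holds on all of $\partial W$. Hence $\partial D+c\subset\partial D$, which forces $c=0$. ∎

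Define the **action** by $\mathcal A=p\cdot v-\sigma$. Then
$$d\mathcal A=(p-P)\,dQ+v\,dp .$$
Therefore
$$\iota(q,p)=(Q,p;\ p-P,\ v)\in T^*(T^n\times\mathbb R^n)$$
is an exact Lagrangian embedding of $W$ with primitive $\mathcal A$. It meets the zero section exactly at the fixed points of $\Phi$.

Put $M=T^n\times S^n$, where $S^n=\mathbb R^n\cup\{\infty\}$.

**Lemma 3.** *The Lagrangian $\iota(W)$ extends to a closed connected exact Lagrangian $L\subset T^*M$ with the following properties.*

1. *Over $T^n\times(S^n\setminus D')$, for a slightly larger ball $D'$, it is the graph of $dh$, where $h=h(p)$ is a Morse function. The primitive $\mathcal A$ extends to $L$ and equals $h$ there.*
2. *Its intersection with the zero section consists of the fixed points of $\Phi$ and the tori $T^n\times\{p_i\}$, where the $p_i$ are the critical points of $h$.*
3. *The Morse indices $d_i$ of the $p_i$ satisfy $\sum_i(-1)^{d_i}=\chi(S^n)-\ell$.*

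*Proof.* By Lemma 2, $q\mapsto Q(q,p)$ is a diffeomorphism of $T^n$ for $p\in\partial D$, and hence for nearby $p$. So over an inner collar, $\iota(W)$ is the graph of $dS$, where $S(Q,p)=\mathcal A$. On $T^n\times\partial D$ we have $\partial_QS=0$ and $\partial_pS=v\ne0$.

Extend $S$ smoothly across the boundary, and let $\bar S(p)$ be its average over $Q$. Let $r$ be a collar coordinate, positive outside $D$. Then $S-\bar S=r\,a(Q,p)$ with $a$ smooth.

For fixed $p\in\partial D$, only the normal component of $\partial_pS$ depends on $Q$. Hence
$$I_p=v(T^n\times\{p\})$$
is a segment, possibly a point. It misses $0$ and contains $d\bar S(p)$.

Choose $\beta:\mathbb R\to[0,1]$ equal to $1$ near $(-\infty,0]$ and to $0$ near $[\delta,\infty)$, with $|r\beta'|\le\delta$. This is possible because $\int_0^\delta dr/r=\infty$. Put
$$S'=\bar S+\beta(r)\,r\,a .$$
For $0\le r\le\delta$, the vector $\partial_pS'$ is within $O(\delta)$ of a convex combination of $d\bar S$ and $\partial_pS$ at the corresponding boundary point. It is therefore within $O(\delta)$ of some $I_p$, and is nonzero for small $\delta$.

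Let $D'=D\cup\{0\le r\le\delta\}$. Extend $\bar S$ from a neighbourhood of $\partial D'$ to a Morse function $h$ on the exterior. Glue the graphs of $dS'$ and $dh$ to $\iota(W)$. This gives (1) and (2).

Since each $I_p$ is convex, $d\bar S$ has degree $\ell$ on $\partial D$, and hence on $\partial D'$. The Poincaré–Hopf theorem gives (3). ∎

## 3. A lemma on filtered complexes

This lemma replaces the usual cup-length argument. It is a variant of the ghost-map arguments of homological algebra, in the spirit of the class inequality of [ABI].

**Lemma 4.** *Let $C^n\to C^{n-1}\to\dots\to C^0$ be filtration-preserving chain maps between acyclic complexes of vector spaces, with finite filtrations $0=C^j_0\subset\dots\subset C^j_e=C^j$. Suppose the indices $i$ are divided into two types.*

- *At a **rigid** index, the spaces $H(C^j_i/C^j_{i-1})$ have finite total dimension, and all $n$ maps induce isomorphisms between them.*
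- *At a **ghost** index, all $n$ maps induce zero on these spaces.*

*If there are at most $n$ ghost indices, then $\sum_{i\ \mathrm{rigid}}\chi(C^0_i/C^0_{i-1})=0$.*

*Proof.* Over a field, a finitely filtered complex is filtered homotopy equivalent to one whose differential strictly lowers the filtration. We make this replacement, so that each layer equals its homology.

Split the filtrations of $C^n$ and $C^0$ as graded vector spaces. Let $A\subset C^n$ and $A'\subset C^0$ be the sums of the rigid summands, and let $C^0\to A'$ be the projection. The composite $A\to C^0\to A'$ is an isomorphism on associated graded spaces, hence a filtered isomorphism.

Identify $A$ with its image in each $C^j$, and put $B^j=\ker(C^j\to A')$. Then $C^j=A\oplus B^j$ as filtered spaces. The given maps are the identity on $A$ and send $B^j$ to $B^{j-1}$. The associated graded of $B^j$ is concentrated at the ghost indices.

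Let $B^j(r)$ be the part of $B^j$ of filtration at most the $r$-th ghost index. Set $B^j(0)=0$, and $B^j(r)=B^j$ if $r$ exceeds the number of ghost indices. By hypothesis,
$$B^j(r)\ \text{ maps into }\ B^{j-1}(r-1),\qquad B^j(n)=B^j. \tag{1}$$
So $B^n$ maps to zero in $C^0$. Thus $A\subset C^0$ is the image of a chain map, and is a subcomplex. It suffices to show that it is acyclic.

Let $a\in A$ be a nonzero cycle in $C^0$, of filtration exactly $i$. The index $i$ is rigid. Let $r$ be the number of ghost indices below it.

In $C^n$, the element $da$ maps to zero in $C^0$ and has filtration at most $i$. So it lies in $B^n(r)$. By (1), $a$ is a cycle in $C^{n-r}$, and therefore $a=dx$ there.

By (1) again, the image of $x$ in $C^0$ has the form $a'+b$, with $a'\in A$ and $b\in B^0(r)$. Hence $a-da'=db$ is a cycle of $A$ of filtration less than $i$. By induction on $i$, the cycle $a$ is a boundary in $A$. ∎

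## 4. Proof of Theorem A

### Unwrapping the torus

Let $\Bbbk=\mathbb F_2$ and $\Lambda=\Bbbk[z^{\pm1}]$. Let $\Lambda'$ be obtained from $\Lambda$ by inverting all the elements $z^k-1$, $k\geq1$. Let $\Lambda^\sharp$ be the complex $\Lambda\to\Lambda'$ in degrees $0,1$. Regard these as local systems on a circle, with monodromy $z$.

The system $\Lambda$ corresponds to the universal cover. The only cohomology of the complex $\Lambda^\sharp$ is
$$\Lambda'/\Lambda=\varinjlim_k\Lambda/(z^k-1),$$
in degree $1$. This is the limit of the direct images of $\Bbbk$ under $q\mapsto kq$.

On $T^n$ put
$$\mathcal N_j=(\Lambda^\sharp)^{\boxtimes j}\boxtimes\Lambda^{\boxtimes(n-j)},\qquad 0\le j\le n.$$
The projection $\Lambda^\sharp\to\Lambda$ gives maps $\mathcal N_j\to\mathcal N_{j-1}$ with two properties.

**(a)** *They are locally null-homotopic.* Indeed, $\Lambda^\sharp\to\Lambda$ is zero on cohomology, so it is null-homotopic as a map of complexes of vector spaces.

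**(b)** *They induce isomorphisms between the complexes $R\Gamma(T^n;\mathcal N_j)\simeq\Bbbk[-n]$.* Indeed, the cohomology of the circle is computed by $z-1$. This map is invertible on $\Lambda'$, and injective on $\Lambda$ with cokernel $\Bbbk$. Now apply the Künneth formula.

### The action filtration

We use Guillermou's quantization theorem [Gu]; see also [V2].

> Let $M$ be a closed connected manifold and $L\subset T^*M$ a closed connected exact Lagrangian with primitive $\mathcal A$. There is $F\in D^b(\Bbbk_{M\times\mathbb R})$ that vanishes for $t\ll0$, is the constant sheaf $\Bbbk$ for $t\gg0$, and whose microsupport off the zero section is
> $$\{(x,\mathcal A(x,\xi);-\tau\xi,\tau):(x,\xi)\in L,\ \tau>0\}.$$

Apply this to the Lagrangian of Lemma 3. Over $T^n\times(S^n\setminus D')$ we have
$$F\simeq\Bbbk_{\{t\ge h(p)\}}. \tag{2}$$
To see this, replace $t$ by $t-h(p)$. Then $F$ is locally pulled back from the $t$-line [KS, 5.4.5], and its only nonzero singular covectors are the positive ones at $t=0$. Its values for $t\ll0$ and $t\gg0$ now give (2).

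Suppose $\Phi$ has finitely many fixed points, possibly none. We may choose $h$ so that its critical values differ from their actions. Let $c_1<\dots<c_e$ be the values of $\mathcal A$ on the intersection of $L$ with the zero section. Choose
$$t_0<c_1<t_1<\dots<c_e<t_e .$$

For $\mathcal N=\mathcal N_j$, pulled back to $M\times\mathbb R$, put
$$G_i(\mathcal N)=R\Gamma\big(M\times(-\infty,t_i);F\otimes\mathcal N\big).$$
Tensoring with $\mathcal N$ does not enlarge the microsupport [KS, 5.4.14]. The microlocal Morse lemma [KS, 5.4.19] and proper base change give $G_0=0$ and $G_e=R\Gamma(M;\mathcal N)$. They also identify the fibre of $G_i\to G_{i-1}$ with
$$E_i(\mathcal N)=R\Gamma\big(M\times\{c_i\};\,R\Gamma_{\{t\ge c_i\}}(F\otimes\mathcal N)\big).$$
By the definition of microsupport, the coefficient sheaf on $M\times\{c_i\}$ is supported at the intersection points of action $c_i$. There are two cases.

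- If $c_i$ is the action of a fixed point, then $E_i$ is a finite sum of stalks. By (a), the maps $E_i(\mathcal N_j)\to E_i(\mathcal N_{j-1})$ vanish on cohomology.
- If $c_i$ is a critical value of $h$, then (2) and the Morse lemma show that $E_i$ is a sum of copies of $R\Gamma(T^n;\mathcal N)[-d]$. There is one for each critical point at that level, with $d$ its index. By (b), the maps are quasi-isomorphisms.

Use Godement resolutions, which are functorial and make the restriction maps surjective. Filter $G_e(\mathcal N_j)$ by the kernels of these restrictions. Add one last step by including it in the acyclic complex
$$C^j=\operatorname{Cone}(\mathrm{id}_{G_e(\mathcal N_j)}).$$
The last layer is $R\Gamma(M;\mathcal N_j)[1]$, which is rigid by (b).

The ghost indices correspond to the actions of the fixed points. By Lemma 3, the rigid layers have total Euler characteristic
$$(-1)^n\Big(\sum_i(-1)^{d_i}-\chi(S^n)\Big)=(-1)^{n+1}\ell\neq0 .$$
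By Lemma 4 there are at least $n+1$ ghost indices. This proves Theorem A. ∎

*Proof of the Corollary.* On $\partial W$ the coordinate $p$ is preserved. So the displacement of $\Phi^k-(w,0)$, divided by $k$, lies in $I_p-w/k$. The segments $I_p-\tau w/k$ miss $0$ for $0\le\tau\le1$. Hence this lift of $\varphi^k$ has linking number $\ell$.

At its fixed points the action is $-\sum_{i<k}\sigma\circ\varphi^i$, which is constant on each orbit of $\varphi$. Apply Theorem A. ∎

## 5. A short cycle of cell attachments

For Theorem B we need a function with few isolated critical points and with critical tori of prescribed signed count. We first construct its sequence of sublevel sets in stable homotopy theory.

Points and tori will alternate in this sequence. This is essential: by VandeBogert [VB], a finite free complex over $\mathbb F_2[\mathbb Z^m]$ with nonzero finite-dimensional homology has rank at least $2^m$. Our saving comes from periodic complexes, which can be smaller. That phenomenon is known for differential modules [ABI, BV].

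### Conventions

Let $m=3s$, $T=T^m$, $\pi=\mathbb Z^m$ and $\Gamma=\mathbb Z[\pi]=\mathbb Z[z_1^{\pm1},\dots,z_m^{\pm1}]$. We work with local systems of spectra on $T$, or equivalently with modules over the commutative ring spectrum $R=\mathbb S[\pi]$. Write $C(X)\in D(\Gamma)$ for the integral chains of a module $X$.

A *$d$-cell* is a copy of $\Sigma^dR$. The constant local system is
$$K=\mathbb S=R/(z_1-1)\otimes_R\dots\otimes_RR/(z_m-1).$$
It has cells in dimensions $0,\dots,m$.

A module is **toral** if it is a finite iterated extension of shifts of $K$. Its Euler characteristic $\chi$ is that of its integral homology, so $\chi(\Sigma^dK)=(-1)^d$.

We use two standard facts.

**(CA)** If $X$ has cells only in dimensions $\le d$ and $Y$ only in dimensions $>d$, then $[X,Y]=0$. The same holds in $D(\Gamma)$.

**(CW)** If $X$ is bounded below, then any bounded-below free complex quasi-isomorphic to $C(X)$ is the cellular complex of a cell structure on $X$.

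The second is the stable form of Wall's theorem [W]. It follows by applying the Hurewicz theorem to the successive cofibres $X/X^{(d)}$.

**Proposition 5.** *There is a sequence $0=X_0\to X_1\to\dots\to X_e=0$ in which every cofibre is $\Sigma^dR$ or $\Sigma^dK$, with $0\le d\le5m$. Exactly $(4m-1)6^s$ cofibres are of the first kind. Those of the second kind satisfy $\sum(-1)^d=-1$.*

### Step 1: a module with a small periodic chain complex

Let $\mathcal P$ be the fibrewise suspension spectrum $\Sigma^\infty_+$ of the path fibration of $S^3$. The two cells of $S^3$ give a cofibre sequence $\mathcal P\to\mathbb S\to\Sigma^3\mathcal P$. Rotating it gives
$$\Sigma^2\mathcal P\xrightarrow{u}\mathcal P\to\mathbb S .$$

Choose $f_1:T^3\to S^3$ of degree $\pm1$. Using quaternion multiplication, define $f:T=(T^3)^s\to S^3$ by
$$f(q_1,\dots,q_s)=f_1(q_1)\cdots f_1(q_s).$$
Then $X=f^*\mathcal P$ is connective and fits in a cofibre sequence
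$$\Sigma^2X\xrightarrow{u}X\to K. \tag{3}$$
Since $S^3$ is simply connected, $\pi$ acts trivially on the homotopy groups of $X$.

We compute $C(X)$ together with $u$. The ring $\mathbb Z[u]$, with $|u|=2$, is both a free differential graded algebra and a commutative one. The chains of $\mathcal P$ form a local system $\mathcal L$ of free rank-one $\mathbb Z[u]$-modules.

Such systems are classified by maps to $BGL_1(\mathbb Z[u])$. For $j\ge2$, the group $\pi_j$ of this space is $\mathbb Z$ if $j$ is odd and $0$ if $j$ is even. This has two consequences.

First, the pullback of $\mathcal L$ under multiplication $S^3\times S^3\to S^3$ is $\mathcal L\boxtimes_{\mathbb Z[u]}\mathcal L$. The two systems agree on $S^3\vee S^3$, and the obstruction on the top cell lies in $\pi_6=0$.

Second, such systems on $T^3$ with trivial action of $\pi_1$ on homology are classified by $H^3(T^3;\mathbb Z)$. The invariant is the extension class of the quotient by $u^2$. For $f_1^*\mathcal L$ it is a generator, because the transgression of the path fibration of $S^3$ is an isomorphism.

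Let $(\mathsf K,d)$ be the Koszul resolution of $\mathbb Z$ over $\mathbb Z[\mathbb Z^3]$, of ranks $1,3,3,1$. Let $w$ send the top generator $e_3$ to the bottom generator $e_0$ and kill the other generators. Then $w$ generates $\operatorname{Ext}^3(\mathbb Z,\mathbb Z)=H^3(T^3;\mathbb Z)$. For the appropriate sign of $\deg f_1$, it follows that $f_1^*\mathcal L$ is represented by
$$\mathsf P_1=(\mathsf K[u],\ d+uw).$$
Hence, compatibly with $u$,
$$C(X)\simeq\mathsf P:=\mathsf P_1\otimes_{\mathbb Z[u]}\dots\otimes_{\mathbb Z[u]}\mathsf P_1\qquad(s\text{ factors}).$$

After inverting $u$, the elements $e_3$ and $de_3+ue_0$ are part of a basis of $\mathsf P_1[u^{-1}]$. They span a contractible subcomplex, and cancelling it leaves six generators. Taking tensor products gives a $u$-linear homotopy equivalence
$$\mathsf P[u^{-1}]\simeq\mathsf Q,$$
where $\mathsf Q$ is free of rank $\rho=6^s$ over $\Gamma[u^{\pm1}]$. Any two consecutive terms of $\mathsf Q$ therefore have total $\Gamma$-rank $\rho$.

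### Step 2: a finite skeleton

Consider the composite $\mathsf P\to\mathsf Q\to\mathsf Q_{>m}$, where the last complex is the quotient consisting of the terms of degree $>m$. Its homotopy fibre $\mathsf F$ is a complex of finitely generated free modules in degrees $\ge0$.

Up to homotopy equivalence, $\mathsf F$ is an extension of $\mathsf Q_{\le m}$ by $\Sigma^{-1}(\mathsf P[u^{-1}]/\mathsf P)$. Both complexes vanish above degree $m$. Thus $\mathsf F$ is exact above degree $m$, and $\mathsf F_m/d\mathsf F_{m+1}$ is projective. Finitely generated projective $\Gamma$-modules are free [Sw]. So $\mathsf F$ has a finite free model in degrees $0,\dots,m$.

Consequently $\mathsf P$ has a free model whose $m$-skeleton is this model of $\mathsf F$, with quotient $\mathsf Q_{>m}$. By (CW) there is a cofibre sequence
$$Z\to X\xrightarrow{g}E .$$
Here $Z$ is finite with cells in dimensions $0,\dots,m$, the module $E$ has cells in dimensions $>m$, and $C(g)$ is the map $\mathsf P\to\mathsf Q_{>m}$.

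### Step 3: shifting $Z$ by two costs $\rho$ cells

By (CA), there are no nonzero maps from $Z$, $\Sigma Z$, $K$ or $\Sigma^{-1}K$ to $\Sigma^2E$. So precomposition gives bijections
$$[E,\Sigma^2E]\xrightarrow{g^*}[X,\Sigma^2E]\xrightarrow{u^*}[\Sigma^2X,\Sigma^2E].$$
Let $\epsilon:E\to\Sigma^2E$ be the unique map with $\epsilon gu=\Sigma^2g$.

The same uniqueness holds in $D(\Gamma)$. Hence $C(\epsilon)$ is the projection $\mathsf Q_{>m}\to\mathsf Q_{>m+2}$ followed by $u^{-1}$. By (CW), the fibre of $\epsilon$ has $\rho$ cells, in dimensions $m+1$ and $m+2$.

Let $Z_j$ be the fibre of $\epsilon^jg:X\to\Sigma^{2j}E$, so that $Z_0=Z$. By induction, $\epsilon^jgu^j=\Sigma^{2j}g$. The octahedral axiom gives maps
$$Z\longrightarrow Z_j\longleftarrow\Sigma^{2j}Z. \tag{4}$$
The cofibre of the left map has $j\rho$ cells, in dimensions $m+1,\dots,m+2j$. The cofibre of the right map is that of $u^j$. By (3) it is an extension of $K,\Sigma^2K,\dots,\Sigma^{2j-2}K$, so it is toral with $\chi=j$.

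### Step 4: the map $Z\to Z_m$ factors through a toral module

Each $z_i-1$ annihilates $\pi_*X$. By induction on cells, a power of it annihilates $[Y,X]$ for any finite module $Y$. Applying this successively for $i=1,\dots,m$, we extend $Z\to X$ over
$$J=Z\otimes_RR/(z_1-1)^{k_1}\otimes_R\dots\otimes_RR/(z_m-1)^{k_m}$$
for suitable exponents $k_i$.

The module $J$ is an iterated extension of modules $\Sigma^dK$ with $0\le d\le m$, and its cells have dimension at most $2m$. By (CA), the map $J\to X$ lifts to $Z_m$. The resulting composite
$$Z\xrightarrow{\alpha}J\xrightarrow{\beta}Z_m$$
is the map in (4), because both maps lift $Z\to X$ and $[Z,\Sigma^{2m-1}E]=0$.

### Step 5: closing up

A *route* is a finite zigzag made of three kinds of steps:

- a forward map whose cofibre is a cell, of weight $0$;
- a forward map with toral cofibre $Y$, of weight $\chi(Y)$;
- a backward map with toral cofibre $Y$, of weight $-\chi(Y)$.

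A map whose cofibre is an iterated extension of given modules factors into maps with those cofibres. In particular, a forward map whose cofibre has $k$ cells is a route of $k$ cell steps.

Let $U=\operatorname{cofib}(Z\to Z_m)$, which has $m\rho$ cells. Let
$$U'=\operatorname{cofib}\big((\alpha,\beta\alpha):Z\to J\oplus Z_m\big).$$
Projection to $Z_m$ gives a map $U'\to U$ with cofibre $\Sigma J$. A shear automorphism of $J\oplus Z_m$ identifies $U'$ with $\operatorname{cofib}(\alpha)\oplus Z_m$. This gives a map $U'\to\Sigma Z\oplus Z_m$, also with cofibre $\Sigma J$. Together with (4), we obtain a route
$$\gamma:\qquad U\leftarrow U'\to\Sigma Z\oplus Z_m\leftarrow\Sigma Z\oplus\Sigma^{2m}Z$$
of weight $-m$, with no cell steps.

Now concatenate the following five routes.

| Route | Cell steps | Weight |
|---|---|---|
| $0\to U$ | $m\rho$ | $0$ |
| $\gamma$ | $0$ | $-m$ |
| the suspension of (4), with $j=2m-1$, on the summand $\Sigma Z$ | $(2m-1)\rho$ | $2m-1$ |
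| $\Sigma^{2m-1}\gamma$, traversed backwards | $0$ | $-m$ |
| $\Sigma^{2m-1}U\to0$ | $m\rho$ | $0$ |

The third and fourth routes join because
$$\Sigma^{4m-1}Z\oplus\Sigma^{2m}Z\simeq\Sigma^{2m-1}(\Sigma Z\oplus\Sigma^{2m}Z).$$
For the weights, note that odd suspension and reversal each change the sign. The result is a route from $0$ to $0$ with $(4m-1)\rho$ cell steps and weight $-1$.

It remains to remove the backward steps. Replace any pattern $Y_1\leftarrow Y_2\to Y_3$ by $Y_1\to Y'\leftarrow Y_3$, where $Y'$ is the homotopy pushout. This preserves both cofibres. After finitely many replacements, the route has the form
$$0\to\dots\to Y\leftarrow\dots\leftarrow0 .$$
The second half shows that $Y$ is toral, and has weight $-\chi(Y)$. Replace it by the forward map $Y\to0$, whose cofibre $\Sigma Y$ gives the same weight.

Finally, factor each toral step into steps with cofibres $\Sigma^dK$. The dimensions listed in Steps 3 and 4 give $0\le d\le5m$ throughout. This proves Proposition 5. ∎

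## 6. Proof of Theorem B

Suspend the sequence of Proposition 5 by $8m$. Then all shifts satisfy $8m\le d\le13m$, and the signed count is still $-1$. Put $r=(4m-1)6^s$ and $N=30m$.

### Step 1: spaces

We realize the $X_j$ by spaces $T=Y_0\subset Y_1\subset\dots\subset Y_e$ that retract onto $T$. The module $X_j$ will be the suspension spectrum of the pointed homotopy fibre $\widetilde Y_j$ of the retraction. A cofibre $\Sigma^dR$ corresponds to attaching $D^d$, and a cofibre $\Sigma^dK$ to attaching $T\times D^d$.

Suppose $Y_{j-1}$ has been constructed. Then $\widetilde Y_{j-1}$ is $(8m-1)$-connected. By Freudenthal's theorem, $\widetilde Y_{j-1}\to\Omega^\infty\Sigma^\infty\widetilde Y_{j-1}$ is an isomorphism on $\pi_i$ for $i\le16m-2$.

Since $d-1+m\le14m-1$, obstruction theory shows that the next stable attaching map comes from a map $S^{d-1}\to\widetilde Y_{j-1}$, or from a fibrewise pointed map of $T\times S^{d-1}$ over $T$. Attach along this map to obtain $Y_j$.

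Since $X_e=0$, the simply connected space $\widetilde Y_e$ is acyclic. So $T\subset Y_e$ is a homotopy equivalence.

### Step 2: manifolds

Starting with $V_0=T\times D^N$, we build parallelized compact manifolds $V_j\simeq Y_j$ of dimension $31m$, with spines of dimension at most $14m$.

The next attaching map has source $\Theta\times S^{d-1}$, where $\Theta$ is a point or $T$. This source has dimension less than $14m$. By general position, the map is homotopic to an embedding in $\partial V_{j-1}$.

The parallelizations of $V_{j-1}$ and $\Theta\times D^d$ stably trivialize the normal bundle of this embedding. That bundle has rank at least $17m$, so the stable trivialization comes from an actual one. Attach
$$\Theta\times D^d\times D^{31m-d-\dim\Theta}$$
with this framing. The parallelization then extends over $V_j$.

The cobordism $V_e\setminus\operatorname{int}V_0$ has ordinary handles only of indices between $8m$ and $14m$. So both boundary inclusions are isomorphisms on $\pi_1$. Since $V_0\subset V_e$ is a homotopy equivalence, excision and duality in the universal cover show that it is an $h$-cobordism.

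The Whitehead group of $\mathbb Z^m$ vanishes, by the theorem of Bass, Heller and Swan. The $s$-cobordism theorem therefore gives $V_e\cong T\times D^N$, by a diffeomorphism that fixes $T\times0$.

The handle decomposition now gives a function $G$ on $T\times\mathbb R^N$, equal to $|x|^2+\mathrm{const}$ for large $|x|$. Its critical set consists of $r$ nondegenerate points and finitely many parametrized tori, each homotopic to $T\times0$. In handle coordinates $(q,\zeta_-,\zeta_+)$ near the $i$-th torus,
$$G=c_i-|\zeta_-|^2+|\zeta_+|^2,\qquad\zeta_-\in\mathbb R^{d_i}.$$
Including the minimum in $V_0$, we have
$$\sum_i(-1)^{d_i}=1-1=0. \tag{5}$$

### Step 3: straightening the tori

By general position, a compactly supported ambient isotopy takes the tori to distinct standard tori $T\times\{x_i\}$. By uniqueness of tubular neighbourhoods, we may also assume that the handle coordinates near them are
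$$(q,\zeta)\mapsto(q,x_i+A_i(q)\zeta),\qquad A_i:T\to O(N).$$

The local formula for $G$ is unchanged if we transform $\zeta_+$ by a map $T\to O(N-d_i)$. Since $N-d_i>m$, the map $[T,O(N-d_i)]\to[T,O(N)]$ is onto. We can therefore make $A_i$ homotopic to the constant identity map. A further isotopy makes it equal to the identity.

Thus we may assume that $G(q,x)$ is independent of $q$ for $x$ near each $x_i$.

### Step 4: cutting the tori out of the domain

Let $\bar G(x)$ be the average of $G$ over $T$. Let $\Omega_0\subset\mathbb R^N$ be the projection of the support of $G-\bar G$. This set is compact and misses the $x_i$. It contains the projections of the isolated critical points.

Since $n>N$, we can write $p=(x,y)\in\mathbb R^N\times\mathbb R^{n-N}$. Put
$$H(q,x,y)=\bar G(x)+\beta(|y|)\big(G(q,x)-\bar G(x)\big)+\kappa|y|^2,$$
where $\beta=1$ near $0$ and $\beta=0$ on $[1,\infty)$.

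For large $\kappa$, the derivative $\partial_yH$ is a positive multiple of $y$. So the critical set of $H$ is that of $G$, placed at $y=0$, with the same indices.

Outside $\Omega=\Omega_0\times\{|y|\le1\}$, the function $H$ equals
$$h(p)=\bar G(x)+\kappa|y|^2 .$$
The critical points of $h$ outside $\Omega$ are exactly the points $(x_i,0)$.

Take a large round ball that contains $\Omega$ and these points, and on whose boundary $\nabla h$ points outward. The rays from the points $(x_i,0)$ in a fixed $y$-direction are disjoint and miss $\Omega$. Remove thin neighbourhoods of these rays from the ball and smooth the corners.

The result is a smooth ball $D$ that contains $\Omega$ in its interior and contains none of the $(x_i,0)$. By (5), the degree of $\nabla h$ on $\partial D$ is
$$1-\sum_i(-1)^{d_i}=1 .$$
On $T\times D$ the function $H$ has exactly $r$ critical points, all nondegenerate.

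### Step 5: the remaining angles

On $T^n\times D$ consider
$$H+\varepsilon\,\theta(p)\sum_{i>m}\cos2\pi q_i,$$
where $\theta$ is supported in the interior of $D$ and equals $1$ near $\Omega$. Since $\nabla h\ne0$ on $D\setminus\Omega$, for small $\varepsilon>0$ this function has exactly
$$r\,2^{n-m}=(12s-1)(3/4)^s2^n$$
critical points, all nondegenerate.

Compose it with a diffeomorphism $B^n\to D$ in the variable $p$. This preserves the number of critical points, their nondegeneracy, and the degree of the $p$-gradient. The resulting function is independent of $q$ near the boundary, so its flow preserves $T^n\times B^n$. Lemma 1 completes the proof. ∎

## 7. Proof of Theorem C

Let $k\in\mathbb Z^n\setminus0$ be tangent to a nonempty open set $O\subset\partial D$. Necessarily $n\ge2$.

In the cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$, with coordinates $(\theta,x)$, consider the curve
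$$\mathcal Z:\quad(\gamma(t),\xi(t))=\Big(t+\tfrac1\pi\sin2\pi t,\ \sin2\pi t\Big).$$
It is a sheared graph, so it is embedded. The derivative $\gamma'$ changes sign at exactly two points, which we call the folds.

Choose a function $\eta>0$ on $\mathcal Z$ with $\eta'>0$ at both folds. Since $\gamma'$ takes both signs, we can increase $\eta$ away from the folds to arrange $\oint_{\mathcal Z}\eta\,d\theta=0$. There is then a function $a$ near $\mathcal Z$ with $da=\eta\,d\theta$ at every point of $\mathcal Z$.

Since $a_x$ vanishes on $\mathcal Z$, along the curve we have
$$(a_{x\theta},a_{xx})=\lambda\,(\xi',-\gamma')$$
for some function $\lambda$. Differentiating $a_\theta=\eta$ at a fold gives $\lambda\xi'^2=\eta'$. So $\lambda>0$ at the folds.

Let $\zeta$ be a function vanishing on $\mathcal Z$ with gradient $(\xi',-\gamma')$ there. Adding $\kappa\zeta_x\zeta^2$ to $a$ preserves $da$ along $\mathcal Z$ and adds $2\kappa\gamma'^2$ to $\lambda$. For large $\kappa$ we obtain $\lambda>0$ everywhere. Then $a_x$ vanishes transversally along $\mathcal Z$.

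Extend $a$ to the cylinder so that $a=x$ for large $|x|$. The set $\mathcal Z'=\{a_x=0\}\setminus\mathcal Z$ is compact. Choose a compactly supported map $b$ from the cylinder to $\mathbb R^{n-1}$, with $b=0$ on $\mathcal Z$ and $|b|=2$ on $\mathcal Z'$. Put
$$H_0(\theta,x,y)=a(\theta,x)+|y-b(\theta,x)|^2$$
for $(x,y)$ in the ellipsoid $D_0=\{x^2/\mu^2+|y|^2\le1\}$, with $\mu$ large.

The $(x,y)$-gradient vanishes exactly when $y=b$ and $a_x=0$. Within $D_0$ this happens only on $\mathcal Z\times0$, which lies in the interior. There $\partial_\theta H_0=\eta>0$. So $H_0$ has no critical point.

For generic $\theta$, each zero of the $(x,y)$-gradient has local degree $\operatorname{sign}a_{xx}=-\operatorname{sign}\gamma'$. Since $\mathcal Z$ winds once around the cylinder, the total degree is $-1$.

Near $(\mu,0)\in\partial D_0$ the function $H_0$ is independent of $\theta$. Choose a diffeomorphism $\psi:D\to D_0$ that takes $\partial D\setminus O$ into this neighbourhood. To obtain one, identify both domains with $B^n$ and use a Möbius transformation with repelling point in $O$. Set
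$$H(q,p)=H_0(k\cdot q,\psi(p)).$$

Then $\dot p=-(\partial_\theta H_0)\,k$. This is tangent to $\partial D$ on $O$ and vanishes on $\partial D\setminus O$. So the flow preserves $W$. By Lemma 1, its short-time maps have $\ell=-1$ and no fixed point. ∎

**Remark.** On the round ball, the same formula with any $k\neq0$ and any $\psi$, extended to $T^*T^n$, gives a Hamiltonian map with $\ell=-1$ and no fixed point in $W$. This map does not preserve $W$. So invariance of $W$ cannot be dropped from Theorem A, and the avoiding-rays condition of [FU1] cannot be replaced by a nonzero degree.
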